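\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Larsen's conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rank}

\title[Larsen's conjecture]{Larsen's conjecture for abelian surfaces, for abelian covers of the line, and for Galois groups with a finitely generated Sylow subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Larsen conjectured that a nonzero abelian variety has infinite rank over any field that has finitely generated absolute Galois group and is not algebraic over a finite field. We prove this, in every characteristic, for all elliptic curves and all abelian surfaces. More generally, we prove it for every abelian variety that geometrically shares an isogeny factor with the Jacobian of an abelian cover of the projective line. We also prove it for all abelian varieties when one Sylow subgroup of the absolute Galois group is finitely generated. In all these cases, the rational Mordell--Weil group over each finite Galois extension is a free Galois module of infinite rank.
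\end{abstract}
\maketitle

\section{Introduction}

Write $G_K$ for the absolute Galois group of a field $K$, and call $K$ \emph{locally finite} if it is algebraic over a finite field. For an abelian variety $A/K$, put $\rk A(K)=\dim_\Q A(K)\otimes\Q$. Generation of profinite groups is meant topologically, and their homomorphisms are continuous.

Let $k$ be an infinite finitely generated field. Frey and Jarden \cite{FyJ} proved that a nonzero abelian variety over $k$ has infinite rank over the fixed field of \emph{almost every} tuple $(\sigma_1,\dots,\sigma_n)\in G_k^n$. Larsen \cite{La} proposed that there are no exceptional tuples. In its usual general form, the conjecture reads as follows.

\begin{conj}
If $K$ is not locally finite and $G_K$ is finitely generated, then every nonzero abelian variety over $K$ has infinite rank.
\end{conj}

The parallelopipeds of positive rank twists of \cite{IL11} belong to one approach to this problem. Indeed, an $(n+1)$-dimensional space of square classes contains a nontrivial class whose square root is fixed by any $n$ given automorphisms. See the survey \cite{IL19}. Larsen's conjecture would also follow, by \cite{FP}, from the conjecture of Junker and Koenigsmann \cite{JK} that every infinite field with finitely generated $G_K$ is \emph{ample}. This means that every smooth curve with one rational point has infinitely many.

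\subsection*{Previous results}
The strongest unconditional results we know of are the following. Throughout, $K$ is not locally finite.

For an arbitrary finitely generated $G_K$:
\begin{itemize}
\item Im and Larsen \cite{IL13} proved the conjecture in characteristic $\ne2$ when $A$ receives a nonconstant $K$-morphism from a curve $y^2=\prod_{i=1}^{2g+2}(x-a_i)$ with all $a_i\in K$. For abelian surfaces in characteristic $0$, and ordinary ones in odd characteristic, this gives infinite rank after a finite extension of the field of definition.
\item Im and Larsen \cite{IL25} recently proved the conjecture for all elliptic curves in characteristic $0$. They leave abelian surfaces open.
\item Choi, Im and Kim \cite{CIK} treated non-isotrivial elliptic curves of analytic rank $1$ over global function fields of characteristic $>3$.
\end{itemize}

For an arbitrary abelian variety:
\begin{itemize}
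\item Im and Larsen \cite{IL08} proved the conjecture when $G_K$ is procyclic and the characteristic is not $2$.
\item If $G_K$ is a pro-$p$ group, then $K$ is ample \cite{CT,Ja}, so the rank is infinite by \cite{FP}.
\item Johnson \cite{Jo} proved that $A(K)$ is Zariski dense if some prime does not divide the order of $G_K$.
\end{itemize}

\subsection*{New results}
We write $|K|$ for the cardinality of $K$. It is the largest possible value of the rank.

\begin{mainthm}\label{A}
Larsen's conjecture holds in dimensions $1$ and $2$, in every characteristic. More precisely, suppose that $K$ is not locally finite and that each finite separable extension of $K$ has only finitely many separable quadratic extensions. Then $\rk A(K)=|K|$ for every elliptic curve and every abelian surface $A/K$.
\end{mainthm}

This is a special case of a theorem in arbitrary dimension.

\begin{mainthm}\label{B}
Let $\Gamma$ be a finite abelian group. Suppose that $K$ is not locally finite and that $\Hom(G_L,\Gamma)$ is finite for every finite separable extension $L/K$. Let $A/K$ be an abelian variety. Suppose that over $\Kb$ there are a smooth connected projective curve $X$, a Galois cover $X\to\PP^1$ with group $\Gamma$, and a nonconstant morphism $X\to A_{\Kb}$. Then $\rk A(K)=|K|$.
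\end{mainthm}

The finiteness hypotheses in both theorems hold when $G_K$ is finitely generated, because its open subgroups are then finitely generated. In Theorem~\ref{B}, the curve, its branch points and its map to $A$ need not be defined over $K$, and wild ramification is allowed. So the conjecture holds for the Jacobians of all hyperelliptic, superelliptic, Fermat and Artin--Schreier curves, for all their nonzero factors, and for all twists of these.

The next theorem puts no condition on $A$. It does not require $G_K$ itself to be finitely generated.

\begin{mainthm}\label{C}
Suppose that $K$ is not locally finite and that, for at least one prime $p$, a Sylow pro-$p$ subgroup of $G_K$ is finitely generated (possibly trivial). Then $\rk A(K)=|K|$ for every nonzero abelian variety $A/K$.
\end{mainthm}

This covers the procyclic, pro-$p$ and prime-to-$p$ groups above, in every characteristic. It also covers every finitely generated $G_K$ that has an open pronilpotent or prosupersolvable subgroup, since the Sylow $2$-subgroup of such a subgroup is a quotient of it. Theorem~\ref{degrees} below is more general still.

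\begin{maincor}\label{D}
\leavevmode
\begin{enumerate}
\item In the situation of Theorem~\ref{A}, \ref{B} or \ref{C}, and for every finite Galois extension $L/K$, the $\Q[\Gal(L/K)]$-module $A(L)\otimes\Q$ is free of rank $|K|$.
\item In the situation of Theorem~\ref{A} or \ref{C}, $A(K)$ is Zariski dense in $A$. The Junker--Koenigsmann conjecture holds for curves of genus $1$ in every characteristic.
\item Let $k$ be an infinite finitely generated field, and let $A/k$ satisfy the geometric hypothesis of Theorem~\ref{B} for some $\Gamma$. For all $n,\rho\ge1$ there is a finite Galois extension $F/k$ such that $\rk A(F^H)\ge\rho$ for every subgroup $H\le\Gal(F/k)$ generated by $n$ elements.
\end{enumerate}
\end{maincor}

We do not prove Larsen's conjecture in full. For example, it remains open for a general abelian variety of dimension $\ge3$ when $G_K$ is free profinite of rank $\ge2$.

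\subsection*{Method}
Section~\ref{sec:cover} gives a criterion for infinite rank. It suffices to find a finite cover of an open subset of affine space to which every rational point lifts, together with a map to $A$ that is nonconstant on each component. The use of Hilbert irreducibility and bounded torsion for such purposes goes back to \cite{La,IL08}. We construct the covers by Weil restriction, in two different ways.

For Theorem~\ref{B} we start from the Hales--Jewett colouring of \cite{IL13} and the idea of taking traces from \cite{IL25}. To handle wild covers, we colour combinatorial lines instead of points and work in a generalized Jacobian. To control the traces, which is the main difficulty in \cite{IL25}, we use Weil restriction to turn the conjugates of the parameter into independent variables.

For Theorem~\ref{C} we use reducible members of a linear system, as in \cite{CT,IL08}. The new step is to take the curve in $\Res_{L/K}A_L$ instead of $A$. A divisor then yields a $K$-point of $A$ as soon as it becomes reducible over $L$.

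\subsection*{Reduction to perfect fields}
Let $K'$ be the perfect closure of $K$. Then $G_{K'}=G_K$ and $|K'|=|K|$. Moreover $A(K')/A(K)$ is torsion, because multiplication by the characteristic, if positive, factors through Frobenius. So in Sections~\ref{sec:AB} and \ref{sec:C} we may assume that $K$ is perfect.

\section{A covering criterion}\label{sec:cover}

We use two known facts about an infinite finitely generated field $k$.

\begin{itemize}
\item[(H)] The field $k$ is Hilbertian \cite[Theorem 13.4.2]{FJ}. Thus, given a dense open $U\subset\Aff^n_k$ and finitely many connected finite \'etale covers $Y_i\to U$, the points $u\in U(k)$ for which every fibre $(Y_i)_u$ is connected are Zariski dense.
\item[(T)] For an abelian variety $A/k$ and an integer $d$, only finitely many torsion points of $A$ are defined over separable extensions of $k$ of degree at most $d$ \cite[Proposition 6]{IL13}.
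\end{itemize}

\begin{prop}\label{criterion}
Let $K$ be a field that is not locally finite, $A/K$ an abelian variety, and $U\subset\Aff^n_K$ a dense open subset. Let $\pi\colon Y\to U$ be finite \'etale, and let $\psi\colon Y\to A$ be a $K$-morphism. Suppose that
\begin{enumerate}
\item[(i)] $\pi(Y(K))=U(K)$;
\item[(ii)] $\psi$ is nonconstant on every connected component of $Y_{\Kb}$.
\end{enumerate}
Then $\rk A(K)=|K|$.
\end{prop}

\begin{proof}
Suppose first that the rank is finite. Choose an infinite finitely generated subfield $k\subset K$ over which $A,U,Y,\pi,\psi$ are defined and such that $A(k)$ spans $A(K)\otimes\Q$. We now work over $k$. Let $Y_1,\dots,Y_m$ be the connected components of $Y$, and let $d=\deg\pi$. By (T), some integer $M\ge1$ kills every torsion point of $A$ defined over a separable extension of degree at most $d^2$.

Let $W_i\subset Y_i\times_UY_i$ be the open set on which $M\psi(y)\ne M\psi(y')$. We claim that it is nonempty. Otherwise the two morphisms agree, since $Y_i\times_UY_i$ is reduced. Then $M\psi|_{Y_i}$ descends to a morphism $U\to A$. This is constant, because $U$ is a rational variety. Multiplication by $M$ is finite, so $\psi$ is constant on the geometric components of $Y_i$, contrary to (ii).

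The image $U_i$ of $W_i$ in $U$ is therefore a nonempty open set. By (H), choose $u\in\bigcap_iU_i(k)$ such that each $(Y_i)_u$ is connected. By (i), for some $i$ there is a point $y_0\in Y_i(K)$ above $u$. It is separably algebraic over $k$. By the choice of $k$, a positive multiple of $\psi(y_0)$ lies in $A(k)$.

The group $G_k$ acts transitively on the geometric points of $(Y_i)_u$. Hence $\psi(y)-\psi(y')$ is torsion for any two of these points $y,y'$. This difference is defined over a separable extension of degree at most $d^2$, so it is killed by $M$. That contradicts $u\in U_i$. Thus the rank is infinite, which proves the proposition for countable $K$.

Now let $K$ be uncountable and suppose that $\rk A(K)<|K|$. The torsion subgroup is countable, so $|A(K)|<|K|$. Choose a subfield $k\subset K$ with $|k|<|K|$ over which all the data are defined and for which $A(k)=A(K)$. There is a point $u\in U(K)$ whose coordinates are algebraically independent over $k$. A lift $y\in Y(K)$ of $u$ is a generic point of a component of the $k$-scheme $Y$. By (ii), $\psi(y)\notin A(k)$, a contradiction.
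\end{proof}

\section{A Ramsey theorem for generalized Jacobians of the line}

Put $[r]=\{1,\dots,r\}$. An \emph{$m$-variable word} of length $N$ is a string of $N$ symbols from $[r]\cup\{*_1,\dots,*_m\}$ in which every variable $*_j$ occurs. A one-variable word is called a \emph{line}, and its variable is written $*$. Substituting $i\in[r]$ in a line $\lambda$ gives a point $\lambda(i)\in[r]^N$.

If $w$ is an $m$-variable word, the \emph{lines of $w$} are the words $w(v_1,\dots,v_m)$ with all $v_j\in[r]\cup\{*\}$ and at least one $v_j=*$. We need the following case of the Graham--Rothschild theorem.

\begin{thm}[\cite{GR}]\label{GR}
For all positive integers $r,m,c$ there is an $N$ with the following property. For every colouring of the lines of length $N$ with $c$ colours, there is an $m$-variable word of length $N$ all of whose lines have the same colour.
\end{thm}

\begin{prop}\label{ramsey}
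Let $L$ be an infinite field, let $a_1,\dots,a_r\in L$ be distinct, and let $e\ge2$. Put
\[
R=L[x]\Big/\prod_{i=1}^r(x-a_i)^e .
\]
Let $\delta\colon R^\times\to\Delta$ be a homomorphism to a finite abelian group, with $\delta(L^\times)=0$. Then there are a finite set $S\subset L$ and a finite set $\Lambda$ of polynomials of degree one over $L$ such that:
\begin{enumerate}
\item[(a)] $\ell^{-1}(a_i)\in S$ for all $\ell\in\Lambda$ and all $i$;
\item[(b)] for each $s\in L\setminus S$ there is an $\ell\in\Lambda$ with $\delta(\ell(s)-x)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $R$ with $(L[\varepsilon]/\varepsilon^e)^r$ by $x\mapsto(a_i+\varepsilon)_i$. Then $\delta(z_1,\dots,z_r)=\sum_i\delta_i(z_i)$ for homomorphisms $\delta_i\colon(L[\varepsilon]/\varepsilon^e)^\times\to\Delta$, and
\begin{equation}\label{scalars}
\sum_i\delta_i(z)=0\qquad(z\in L^\times).
\end{equation}

Take $N$ from Theorem~\ref{GR}, with $m=e$ and $c=|\Delta|^{r^2+r}$. Since $L$ is infinite, we can choose $h_1,\dots,h_N\in L$ with no nonempty subsum equal to zero. For $q\in[r]^N$ put $b(q)=\sum_jh_ja_{q_j}$, and let $S=b([r]^N)$.

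For a line $\lambda$, let $h_\lambda\neq0$ be the sum of the $h_j$ over the positions occupied by $*$. Then
\[
b(\lambda(i))=c_\lambda+h_\lambda a_i
\]
with $c_\lambda$ independent of $i$. Let $\Lambda$ consist of the polynomials $\ell_\lambda(s)=(s-c_\lambda)/h_\lambda$. This gives (a).

Fix $s\in L\setminus S$ and put $z(q)=s-b(q)\in L^\times$. The $i$th component of $h_\lambda(\ell_\lambda(s)-x)$ is $z(\lambda(i))-h_\lambda\varepsilon$. Colour $\lambda$ by the $r^2+r$ elements
\[
\alpha_{ij}(\lambda)=\delta_j\bigl(z(\lambda(i))\bigr),\qquad
\beta_i(\lambda)=\delta_i\Bigl(1-\frac{h_\lambda\varepsilon}{z(\lambda(i))}\Bigr)
\qquad(i,j\in[r]).
\]
Since $\delta(h_\lambda)=0$, we have
\begin{equation}\label{split}
\delta(\ell_\lambda(s)-x)=\sum_i\alpha_{ii}(\lambda)+\sum_i\beta_i(\lambda).
\end{equation}
Choose an $e$-variable word $w$ all of whose lines have the same colour $(\alpha_{ij},\beta_i)$. We show that both sums in \eqref{split} vanish for these lines.

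\emph{The first sum.} The point $w(i,1,\dots,1)$ equals $\lambda(i)$ for $\lambda=w(*,1,\dots,1)$. It also equals $\lambda'(1)$ for $\lambda'=w(i,*,\dots,*)$. Hence $\alpha_{ij}=\alpha_{1j}$ for all $i,j$. By \eqref{scalars},
\[
\sum_i\alpha_{ii}=\sum_i\alpha_{1i}=\sum_i\delta_i\bigl(z(w(1,\dots,1))\bigr)=0.
\]

\emph{The second sum.} Fix $i$ and let $q=w(i,\dots,i)$. For $\nu\in[e]$, let $H_\nu$ be the sum of the $h_j$ over the positions of $*_\nu$ in $w$, and put $y_\nu=H_\nu\varepsilon/z(q)$. Given a nonempty $I\subset[e]$, substitute $*$ for the variables of $w$ indexed by $I$, and $i$ for the others. The resulting line $\lambda$ satisfies $\lambda(i)=q$ and $h_\lambda=\sum_{\nu\in I}H_\nu$. Therefore
\begin{equation}\label{beta}
\delta_i\Bigl(1-\sum_{\nu\in I}y_\nu\Bigr)=\beta_i\qquad(\emptyset\ne I\subset[e]).
\end{equation}
Consider the power series
\[
\Phi(T_1,\dots,T_e)=\prod_{I\subset[e]}\Bigl(1-\sum_{\nu\in I}T_\nu\Bigr)^{(-1)^{|I|}}\in\Z[[T_1,\dots,T_e]].
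\]
If any $T_\nu$ is set to zero, the factors cancel in pairs. So $\Phi-1$ is divisible by $T_1\cdots T_e$. As $\varepsilon^e=0$, it follows that $\Phi(y_1,\dots,y_e)=1$. Applying $\delta_i$ and \eqref{beta} gives
\[
0=\sum_{I\ne\emptyset}(-1)^{|I|}\beta_i=-\beta_i .
\]
Thus (b) holds with $\ell=\ell_\lambda$ for any line $\lambda$ of $w$.
\end{proof}

\section{Abelian covers and abelian surfaces}\label{sec:AB}

We use geometric class field theory in the following form \cite[Chapter VI, \S2]{Se}. Over an algebraically closed field, let $X\to C$ be a connected Galois cover of a smooth projective curve, with abelian group $\Gamma$. Then there are a modulus $\mathfrak m$ on $C$ and a separable isogeny $J'\to J_{\mathfrak m}$ of commutative algebraic groups, with kernel $\Gamma$, such that away from $\mathfrak m$ the cover is the pullback of this isogeny under the canonical map to the generalized Jacobian $J_{\mathfrak m}$. One may enlarge $\mathfrak m$, and one may change the canonical map by a translation.

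\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $K$ is perfect.

\emph{Step 1: points over a finite extension.}
Apply the statement above to $X\to\PP^1$. Choose the coordinate $x$ so that $\infty$ is outside the support of $\mathfrak m$, and enlarge $\mathfrak m$ to $e\sum_{i=1}^r[a_i]$ with $e\ge2$.

Every divisor of degree zero on $\PP^1$ is principal. Hence $J_{\mathfrak m}$ is the quotient by $\mathbb G_m$ of the unit group of $\Kb[x]/\prod_i(x-a_i)^e$, with the divisor of $f$ corresponding to the class of $f$ \cite[Chapter V, \S3]{Se}. In particular, the canonical map $t\mapsto[t]-[\infty]$ sends $t\in\Aff^1\setminus\{a_1,\dots,a_r\}$ to the class of $t-x$.

Choose a finite Galois extension $L/K$ over which the $a_i$, the isogeny $J'\to J_{\mathfrak m}$, and all points of its kernel are defined. Let
\[
X^\circ\to\Aff^1_L\setminus\{a_1,\dots,a_r\}
\]
be the pullback of the isogeny. It is a finite \'etale cover, and $X^\circ_{\Kb}$ is a dense open subset of $X$. After enlarging $L$, we have a nonconstant $L$-morphism $\phi\colon X^\circ\to A_L$.

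Let $R$ be as in Proposition~\ref{ramsey}. The connecting map of the isogeny gives a homomorphism
\[
\delta\colon R^\times\to J_{\mathfrak m}(L)\to H^1(G_L,\Gamma)=\Hom(G_L,\Gamma).
\]
Its target is finite by hypothesis, and it vanishes on $L^\times$. For $t\in L\setminus\{a_1,\dots,a_r\}$, we have $\delta(t-x)=0$ exactly when $t$ lifts to $X^\circ(L)$.

Take $S$ and $\Lambda$ from Proposition~\ref{ramsey}, and put $V=\Aff^1_L\setminus S$. For $\ell\in\Lambda$, let $X_\ell\to V$ be the pullback of $X^\circ$ along $\ell$. By (a), it is finite \'etale. Since $\ell$ has degree one, $X_\ell$ is isomorphic to a dense open subset of $X^\circ$. So it is geometrically connected, and $\phi$ restricts to a nonconstant map $\phi_\ell\colon X_\ell\to A_L$. By (b), every point of $V(L)$ lifts to $X_\ell(L)$ for some $\ell$.

\emph{Step 2: descent to $K$.}
Put
\[
U=\Res_{L/K}V,\qquad Y=\coprod_{\ell\in\Lambda}\Res_{L/K}X_\ell .
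\]
Then $U$ is a dense open subset of $\Aff_K^{[L:K]}$. Define $\psi\colon Y\to A$ on the part indexed by $\ell$ as $\Res_{L/K}\phi_\ell$ followed by the trace $\Res_{L/K}A_L\to A$.

Over $\Kb$, this part of $Y\to U$ becomes $\prod_\sigma X_\ell^\sigma\to\prod_\sigma V^\sigma$, where $\sigma$ runs over $\Gal(L/K)$. It is a connected finite \'etale cover, and on it
\[
\psi\bigl((y_\sigma)_\sigma\bigr)=\sum_\sigma\phi_\ell^\sigma(y_\sigma).
\]
Varying one coordinate shows that this map is nonconstant. Finally, $U(K)=V(L)$ and $Y(K)=\coprod_\ell X_\ell(L)$, so $Y(K)\to U(K)$ is surjective. Proposition~\ref{criterion} gives $\rk A(K)=|K|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Over $\Kb$, every abelian variety is isogenous to a principally polarized one \cite[\S23]{Mu}. In every characteristic, a principally polarized abelian surface over $\Kb$ is either the Jacobian of a smooth curve of genus $2$ or a product of two elliptic curves (Weil; see \cite{OU}). Thus, if $\dim A\in\{1,2\}$, then $A_{\Kb}$ receives a nonconstant map from a curve of genus $1$ or $2$. Such a curve is a separable double cover of $\PP^1$. Apply Theorem~\ref{B} with $\Gamma=\Z/2\Z$.
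\end{proof}

\section{Arbitrary abelian varieties}\label{sec:C}

We deduce Theorem~\ref{C} from the following result, which makes no assumption on $G_K$.

\begin{thm}\label{degrees}
Let $K$ be a field that is not locally finite, and suppose that $\rk A(K)<|K|$ for some nonzero abelian variety $A/K$. Then, for every finite Galois extension $L/K$ and every sufficiently large $d$, there is a separable extension of $K$ of degree $d$ that is linearly disjoint from $L$.
\end{thm}

We first study the linear relations among the points of a generic divisor. Let $C$ be a smooth connected projective curve of genus $g$ over $\Kb$, and let $D$ be a divisor of degree $d\ge2g+2$. The general member of $|D|\cong\PP^{d-g}$ is reduced. Let $\Omega$ be a separable closure of the function field of $|D|$, and write the generic member as $P_1+\dots+P_d$ with $P_i\in C(\Omega)$. Put
\[
\mathcal M=\bigl(\Mor_{\Kb}(C,A)/A(\Kb)\bigr)\otimes\Q .
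\]

\begin{lem}\label{relations}
If $f_1,\dots,f_d\in\mathcal M$ and $\sum_if_i(P_i)=0$ in $(A(\Omega)/A(\Kb))\otimes\Q$, then $f_1=\dots=f_d$.
\end{lem}

\begin{proof}
By Riemann--Roch, the variety
\[
\{(P,Q,E)\in C\times C\times|D| : P\ne Q,\ P+Q\le E\}
\]
is a projective bundle over the complement of the diagonal in $C\times C$. In particular it is irreducible. It follows that the Galois group $\Pi\le S_d$ of the generic divisor is $2$-transitive, and that $(P_i,P_j)$ is a generic point of $C\times C$ whenever $i\ne j$.

The tuples $(f_1,\dots,f_d)$ satisfying the hypothesis form a $\Pi$-stable subspace $\mathcal N$ of $\Q^d\otimes\mathcal M$. By $2$-transitivity, $\Pi$ and $S_d$ have the same centralizer in $\operatorname{End}(\Q^d)$, namely the span of the identity and the all-ones matrix. By the double centralizer theorem, $\Q[\Pi]$ and $\Q[S_d]$ have the same image in $\operatorname{End}(\Q^d)$. Thus $\mathcal N$ is $S_d$-stable.

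Take $(f_1,\dots,f_d)\in\mathcal N$ and subtract its image under the transposition $(i\,j)$. With $h=f_i-f_j$, we obtain $h(P_i)-h(P_j)=0$. Since $(P_i,P_j)$ is generic, some positive multiple of $h$ is represented by a morphism $\tilde h$ for which $(P,Q)\mapsto\tilde h(P)-\tilde h(Q)$ is constant on $C\times C$. Hence $\tilde h$ is constant and $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degrees}]
We may assume that $K$ is perfect. Put $G=\Gal(L/K)$ and $B=\Res_{L/K}A_L$.

\emph{Step 1: a curve with independent maps to $A$.}
Embed $B$ in projective space. Since $K$ is infinite, Bertini's theorem lets us cut $B$ by $\dim B-1$ quadrics through $0$ to obtain a smooth geometrically connected curve $C\subset B$ over $K$ with $0\in C(K)$. (If $\dim B=1$, then $C=B$.)

The curve $C$ lies in no proper abelian subvariety $B'$ of $B_{\Kb}$. Otherwise, pull back a nonzero effective divisor on $B_{\Kb}/B'$ that avoids the origin. This gives a nonzero effective divisor disjoint from $C$, which is impossible because $C$ is a complete intersection of ample divisors.

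We have $B_L=\prod_{\sigma\in G}A_L$. The restrictions of the projections to $C$ are the conjugates $\phi^\sigma$ of one $L$-morphism $\phi\colon C_L\to A_L$, indexed so that $\tau(\phi^\sigma(P))=\phi^{\tau\sigma}(\tau P)$. They are linearly independent in $\mathcal M$. Indeed, a nontrivial relation would give a nonzero homomorphism $B_{\Kb}\to A_{\Kb}$ that vanishes on $C$.

\emph{Step 2: the cover.}
Let $g$ be the genus of $C$ and let $d\ge2g+2$. Suppose that no extension of $K$ of degree $d$ is linearly disjoint from $L$. We will deduce that $\rk A(K)=|K|$, contrary to the hypothesis.

Let $D=d[0]$, and let $U$ be the set of reduced divisors in an affine chart of $|D|\cong\PP_K^{d-g}$. The universal divisor $Z\subset C\times U$ is finite \'etale of degree $d$ over $U$. Let $Z'\to U$ be the finite \'etale cover that parametrizes the nonempty proper subsets of the fibres of $Z$. Let $Y\to U$ be the Weil restriction of $Z'_L\to U_L$ along $U_L\to U$. It is again finite \'etale.

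Explicitly, a geometric point of $Y$ is a pair $(u,(I_\sigma)_{\sigma\in G})$ in which each $I_\sigma$ is a nonempty proper subset of $Z_u$. An element $\tau\in G_K$ sends it to $(\tau u,(\tau I_{\tau^{-1}\sigma})_\sigma)$. The morphism
\[
\psi\colon Y\to A,\qquad
\psi\bigl(u,(I_\sigma)\bigr)=\sum_{\sigma\in G}\ \sum_{P\in I_\sigma}\phi^\sigma(P),
\]
is Galois equivariant, so it is defined over $K$.

\emph{Step 3: every rational point lifts.}
Let $u\in U(K)$. If $G_L$ were transitive on $Z_u(\Kb)$, then $Z_u$ would be the spectrum of a field of degree $d$ linearly disjoint from $L$. So there is a nonempty proper $G_L$-stable subset $I\subset Z_u(\Kb)$. Then $(u,(\sigma I)_\sigma)$ is a point of $Y(K)$ above $u$.

\emph{Step 4: $\psi$ is nonconstant on each geometric component.}
Over $\Omega$, the generic point of a component of $Y_{\Kb}$ is given by nonempty proper subsets $I_\sigma\subset\{P_1,\dots,P_d\}$. The value of $\psi$ there is $\sum_if_i(P_i)$, where
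\[
f_i=\sum_{\sigma\,:\,P_i\in I_\sigma}\phi^\sigma .
\]
Choose $P_i\in I_1$ and $P_j\notin I_1$. The $\phi^\sigma$ are linearly independent, so $f_i\ne f_j$ in $\mathcal M$. By Lemma~\ref{relations}, the value of $\psi$ does not lie in $A(\Kb)$.

Proposition~\ref{criterion} now gives $\rk A(K)=|K|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $P$ be a finitely generated Sylow pro-$p$ subgroup of $G_K$. Its Frattini subgroup $\operatorname{Fr}(P)$ is open in $P$. So there is an open normal subgroup $N=G_L$ of $G_K$ with $N\cap P\subset\operatorname{Fr}(P)$.

Let $F/K$ be a finite separable extension linearly disjoint from $L$. Then $G_F$ surjects onto $G_K/N$. Let $Q$ be a Sylow pro-$p$ subgroup of $G_F$. After conjugating $F$, we may assume that $Q\subset P$. Both $Q$ and $P$ map onto Sylow $p$-subgroups of $G_K/N$, so their images are equal. Hence
\[
P=Q\,(N\cap P)=Q\operatorname{Fr}(P),
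\]
which forces $Q=P$. Thus $p\nmid[F:K]$.

So no separable extension of degree divisible by $p$ is linearly disjoint from $L$. By Theorem~\ref{degrees}, every nonzero abelian variety over $K$ has rank $|K|$.
\end{proof}

\section{Proof of Corollary~\ref{D}}

(1) Let $W$ be an irreducible rational representation of $G=\Gal(L/K)$, and choose a $G$-stable lattice $W_\Z\subset W$. There is a twist $A_W/K$ of $A^{\dim W}$ with $A_W(K)=(W_\Z\otimes A(L))^G$; see \cite{MRS}. Over $\Kb$ it is a power of $A$, so Theorem~\ref{B} or Theorem~\ref{C} applies to it. Therefore
\[
\dim_\Q\bigl(W\otimes A(L)\bigr)^G=|K|.
\]
Rational representations of $G$ are self-dual, so every irreducible one occurs in $A(L)\otimes\Q$ with multiplicity $|K|$. The same holds for the free $\Q[G]$-module of rank $|K|$. By semisimplicity, the two modules are isomorphic.

(2) The identity component $A'$ of the Zariski closure of $A(K)$ is an abelian subvariety over $K$, and $A'(K)$ has finite index in $A(K)$. If $A'\ne A$, Poincar\'e reducibility gives a nonzero abelian subvariety $A''$ over $K$ with $A'\cap A''$ finite. Then $A''(K)$ is finite, contrary to Theorem~\ref{A} or \ref{C}.

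A smooth curve of genus $1$ with a rational point is an open subset of an elliptic curve. If $G_K$ is finitely generated and $K$ is not locally finite, it has infinitely many $K$-points by Theorem~\ref{A}. If $K$ is infinite and locally finite, the same follows from the Hasse bound.

(3) For each $\boldsymbol\sigma\in G_k^n$, Theorem~\ref{B} gives $\rho$ independent points of $A(k^{\mathrm{sep}})$ fixed by $\boldsymbol\sigma$. The tuples fixing these points form an open neighbourhood of $\boldsymbol\sigma$. Finitely many such neighbourhoods cover the compact space $G_k^n$. Let $F/k$ be a finite Galois extension over which all the corresponding points are defined. Given $H$, lift $n$ generators of $H$ to $G_k$. The lifted tuple lies in one of these neighbourhoods, so $A(F^H)$ contains $\rho$ independent points. \qed

\end{document}
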